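\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\bR}{\widehat{\mathbf R}}
\newcommand{\bC}{\mathbf C}
\newcommand{\mm}{\mathbf m}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}

\title[Extending valuations to complete local domains]{Extending valuations to complete local domains: when the value group can be preserved}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{12J20 (primary), 13A18, 13F40, 13J10 (secondary)}

\begin{document}

\begin{abstract}
Let $R$ be an excellent local domain, $\widehat R$ its completion and $\nu$ a valuation centered at $R$. Teissier conjectured that $\nu$ extends to a quotient of $\widehat R$ with the same value group. The main theorem of a recent preprint of Herrera Govantes, Olalla Acosta, Spivakovsky and Teissier asserts more: the extension can be made scalewise-birational at all the birational extensions $R'$ of $R$ dominated by $\nu$ simultaneously. We show that this theorem is false as stated. In every positive characteristic the conjecture itself fails, for a valuation of rank two on a regular local ring of dimension four. The simultaneous statement also fails in characteristic zero. We then give a short proof of a corrected theorem. In residue characteristic zero there is an extension which is scalewise-birational at $R$ and at all sufficiently large $R'$, so the conjecture holds in that case. In arbitrary characteristic the conclusion for large $R'$ holds under a separability hypothesis.
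\end{abstract}

\maketitle

\section{Introduction}

Rings are assumed commutative and unital. We write $m_S$ and $k_S$ for the maximal ideal and the residue field of a local ring $S$, and $\kappa(P)$ for the residue field at a prime ideal $P$.

Fix an excellent local domain $(R,m,k)$, not a field, with fraction field $K$ and completion $\widehat R$. Fix also a valuation $\nu:K^*\twoheadrightarrow\Gamma$ whose valuation ring $R_\nu$ dominates $R$. Motivated by local uniformization, Teissier \cite[5.19]{Te} proposed the following statement.

\medskip
\noindent\textbf{For some prime ideal $P\subset\widehat R$ with $P\cap R=(0)$, the valuation $\nu$ extends to a valuation centered at $\widehat R/P$ whose value group is again $\Gamma$.}
\medskip

A stronger form, involving graded algebras and all the birational extensions of $R$ along $\nu$, was conjectured in \cite{HOST1}. It is the main theorem of the preprint \cite{HOST3} of Herrera Govantes, Olalla Acosta, Spivakovsky and Teissier.

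The aim of this work was a simpler proof of that theorem at full strength. \emph{No such proof exists, because the theorem is false.} We give two counterexamples, locate the error in \cite{HOST3}, and prove a corrected statement. Each counterexample accounts for one of the two restrictions in the corrected statement.

Let $r$ be the rank of $\nu$. We keep the notation of \cite{HOST3}: the isolated subgroups of $\Gamma$ are $\Gamma=\Delta_0\supsetneq\dots\supsetneq\Delta_r=(0)$, the prime ideals of $R_\nu$ are $(0)=\mm_0\subsetneq\dots\subsetneq\mm_r$, and $P_\ell=\mm_\ell\cap R$. Put $K_\ell=\kappa(\mm_\ell)$. We regard $K_\ell$ as a valued field, with valuation ring $R_\nu/\mm_\ell$ and value group $\Delta_\ell$. Thus $\nu=\nu_1\circ\dots\circ\nu_r$, where $\nu_\ell$ is a rank one valuation of $K_{\ell-1}$ with residue field $K_\ell$.

\subsection{Trees}

Let $\T$ be the directed set of local rings $R'$ with $R\subset R'\subset R_\nu$ which are essentially of finite type over $R$ and dominated by $R_\nu$. Their union is $R_\nu$. Put $P'_\ell=\mm_\ell\cap R'$ and $\bR=\varinjlim\widehat{R'}$. A property holds for \emph{sufficiently large} $R'$ if it holds for all $R'$ containing some fixed member of $\T$.

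\begin{definition}
An \textbf{extension of $\nu$ along $\T$} consists of prime ideals $\tilde H'_0\subset\widehat{R'}$, for $R'\in\T$, and of a valuation $\hat\nu_-$, subject to two conditions. The ideals form a tree (they are compatible under inverse images) and satisfy $\tilde H'_0\cap R'=(0)$. The valuation extends $\nu$ and is centered at $\varinjlim\widehat{R'}/\tilde H'_0$.
\end{definition}

For such an extension and $R'\in\T$, consider the graded algebras of the valuation filtrations,
\[
G=\gr_\nu R'\ \subset\ \widehat G=\gr_{\hat\nu_-}\bigl(\widehat{R'}/\tilde H'_0\bigr).
\]

\begin{definition}[\cite{HOST1,HOST3}]\label{def:sb}
Suppose that the value group of $\hat\nu_-$ has rank $r$, with isolated subgroups $\widehat\Delta_\ell\supset\Delta_\ell$. The extension is \textbf{scalewise-birational at $R'$} if $G_0=\widehat G_0$ and the following holds for $0\le\ell<r$. For every nonzero homogeneous $x\in\widehat G$ of degree in $\widehat\Delta_\ell$ there is a nonzero homogeneous $y\in G$ of degree in $\Delta_\ell$ with $xy\in G$.
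\end{definition}

Theorem 1.1 of \cite{HOST3} asserts that some extension along $\T$ is scalewise-birational at every $R'\in\T$. The definition printed there lets $\ell$ start at $1$, but the case $\ell=0$ is intended, since equality of the value groups is stated as a consequence. Part (ii) below uses only $\ell=1$, so it refutes the assertion under either reading.

\begin{theorem}\label{thm:false}
Let $k$ be a field and $R$ the local ring of $\mathbf A^4_k$ at the origin.
\begin{enumerate}
\item[(i)] Suppose that $k$ has characteristic $p>0$. There is a valuation $\nu$ of rank two, centered at $R$ and with residue field $k$, such that every extension of $\nu$ centered at a quotient $\widehat R/P$, with $P$ prime and $P\cap R=(0)$, has a strictly larger value group.
\item[(ii)] In any characteristic, there are a valuation $\nu$ of rank three centered at $R$ and rings $R',R''\in\T$ such that no extension along $\T$ is scalewise-birational at both $R'$ and $R''$.
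\end{enumerate}
\end{theorem}

Return to an arbitrary excellent $R$, and consider the conditions
\begin{itemize}
\item[(S)] for some $R'\in\T$, the extensions $K_\ell/\kappa(P'_\ell)$, $0<\ell<r$, are separable algebraic;
\item[(Z)] the fields $K_\ell$, $0<\ell<r$, have characteristic zero.
\end{itemize}
Condition (Z) holds if $k$ has characteristic zero, and also if $r=1$. The corrected statement is the following.

\begin{theorem}\label{thm:true}
Under {\rm(S)}, there is an extension $\hat\nu_-$ along $\T$, with the same value group and residue field as $\nu$, which is scalewise-birational at all sufficiently large $R'$. Condition {\rm(Z)} implies {\rm(S)}, and under {\rm(Z)} the extension can be chosen scalewise-birational at $R$ as well.
\end{theorem}

In particular Teissier's statement, together with scalewise birationality at $R$, is true in residue characteristic zero. Theorem \ref{thm:false}(i) shows that (S) cannot be omitted. Theorem \ref{thm:false}(ii) shows that ``sufficiently large'' cannot be replaced by ``all'', even under (Z).

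The proof consists in dividing by a regular system of parameters of a formal fibre, once for each $\ell$. It uses neither the implicit prime ideals of \cite{HOST1} nor the theorem on their primality, on which \cite{HOST3} relies.

\medskip
\noindent\textbf{Earlier work.} The rank one case is known, by continuity; see \cite{CG}, \cite[\S2]{HOST1} and \cite[Lemma 1.2]{Cut}. Heinzer and Sally \cite{HS} studied extensions to the completion in dimension two, and de Felipe and Teissier \cite{FT} treated the henselization. The descending induction on $\ell$ in the ring $\bR$ is taken from \cite{HOST1,HOST3}. The factorization of $\widehat{R'}\to\widehat{R''}$ used in Step 1 below, and the idea of going far enough in $\T$ for the situation to stabilize, come from \cite{HOST1}.

The closest precedent for Theorem \ref{thm:false}(i) is due to Cutkosky \cite{Cut}, who showed that the value \emph{semigroup} cannot always be preserved. Our example has the same shape as his: a non-discrete valuation with an infinite residue extension, composed with a discrete one. Valuations of the first kind are studied systematically in \cite{Ku}. The residue field we use is separable but not separably generated, a phenomenon that goes back to Mac Lane \cite{ML}.

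\section{A review of the results used}

\subsection{Regular homomorphisms and dimension}

We use three standard facts.

\begin{itemize}
\item[(A)] (\cite[6.8.3, 7.8.3]{EGA}) Complete noetherian local rings are excellent, and so are algebras essentially of finite type over excellent rings. The map from an excellent local ring to its completion is regular, that is, flat with geometrically regular fibres. Regular homomorphisms of noetherian rings are stable under composition, localization, and base change essentially of finite type.

\item[(B)] (\cite[Theorem 15.1 and Corollary to Theorem 22.5]{Mat}) Let $S\to B$ be a flat local homomorphism of noetherian local rings with $B/m_SB$ regular. Let $t_1,\dots,t_h\in B$ lift a regular system of parameters of $B/m_SB$. Then $\dim B=\dim S+h$, and $B/(t_1,\dots,t_h)$ is flat over $S$, with maximal ideal generated by $m_S$. In particular, if $S$ is regular, every regular system of parameters of $S$ is part of one of $B$.

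\item[(C)] (\cite[Theorem 1]{Ab}, \cite[Theorem 15.5]{Mat}) The rank $r$ and the transcendence degrees of the extensions $K_\ell/\kappa(P_\ell)$ are finite, and $\dim R'\le\dim R$ for all $R'\in\T$.
\end{itemize}

\subsection{Immediate extensions}

An extension $L/E$ of valued fields is \emph{immediate} if it changes neither the value group nor the residue field. If $W$ is the valuation ring of $L$, this is equivalent to
\begin{equation}\label{eq:imm}
L^*=E^*\cdot(1+m_W).
\end{equation}
The completion of a valued field of rank at most one is an immediate extension.

\subsection{The error in \cite{HOST3}}

At each step, the construction of \cite[\S3]{HOST3} divides by an arbitrary tree of primes which is maximal among those having the right contraction. It then compares an order function $\widehat\nu_{2\ell}$ with a valuation $\tilde\nu$. The inclusion of filtrations obtained there gives $\widehat\nu_{2\ell}\le\tilde\nu$. Remark 3 of that paper reads it as the opposite inequality, and the proof of its Lemma 3.6 depends on this reading.

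Maximality is in fact not enough. Let $R=k[x,y,z]_{(x,y,z)}$, and let $\phi\in xk[[x]]$ be transcendental over $k(x)$. Let $\nu$ be the $z$-adic valuation composed with the $x$-adic valuation of $k(x,y)\subset k((x))$, where $y\mapsto\phi$. Put $t=y-\phi\in\widehat R$. Among the primes contained in $(t,z)$ which meet $R$ in $(0)$, both $(t)$ and $(t^2-z)$ are maximal. Modulo the second one $z$ is a square, so the value group must grow. The prime $(t)$, which is generated by a regular parameter of the formal fibre over $(z)$, is the kind of choice made in \S\ref{sec:proof}.

\section{Two counterexamples}

Both examples rest on one observation. Let $\phi\in xk[[x]]$ be transcendental over $k(x)$. Suppose that $\nu$ induces on $k(x,y)$ the $x$-adic valuation given by $y\mapsto\phi$, and that an extension $\hat\nu$ of $\nu$ is non-negative on the image of $k[[x]]$. Then
\begin{equation}\label{eq:large}
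\hat\nu(y-\phi)\ge M\nu(x)\qquad\text{for every integer }M\ge1.
\end{equation}
Indeed, if $q\in k[x]$ is congruent to $\phi$ modulo $x^M$, both $y-q$ and $\phi-q$ have value at least $M\nu(x)$. The value $\infty$ is allowed throughout.

We also note that a series with coefficients in the prime field $k_0$ which is transcendental over $k_0(x)$ remains so over $k(x)$. To see this, expand the coefficients of an algebraic relation in a basis of $k$ over $k_0$.

\subsection{Proof of Theorem \ref{thm:false}(i)}

For a sequence $a_0,a_1,\dots$ in $\{0,x\}$, put
\[
\phi_n=\sum_{j\ge0}a_{n+j}^{\,p^j}\in x\mathbf F_p[[x]],\qquad\text{so that}\qquad\phi_n=\phi_{n+1}^p+a_n.
\]
The uncountably many sequences give distinct series $\phi_0$. We may therefore fix one for which $\phi_0$, and hence every $\phi_n$, is transcendental over $k(x)$.

Let $N=p+1$, let $x,y_0,w_0,w_1$ be independent variables, and put $R=k[x,y_0,w_0,w_1]_{(x,y_0,w_0,w_1)}$. Define elements $y_{n+1},w_{n+2}$ of $K$ recursively by
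\begin{equation}\label{eq:rec}
w_n=y_{n+1}w_{n+1}^N,\qquad y_n=y_{n+1}^p+a_n+w_{n+2}.
\end{equation}
By induction, $y_n,w_n,w_{n+1}$ generate $K$ over $k(x)$. They are thus algebraically independent over $k(x)$, and in particular the recursion never divides by zero. The polynomial rings $A_n=k(x)[y_n,w_n,w_{n+1}]$ form an increasing chain; let $A$ be its union. By \eqref{eq:rec}, there is a homomorphism of $k(x)$-algebras
\[
\rho:A\to k((x)),\qquad\rho(y_n)=\phi_n,\quad\rho(w_n)=0\quad(n\ge0).
\]
Let $O$ be the localization of $A$ at $\ker\rho$.

\begin{lemma}
The ring $O$ is a valuation ring of $K$. Its valuation $v$, normalized by $v(w_0)=1$, has value group $\Z[1/N]$, and $v(w_n)=N^{-n}$.
\end{lemma}

\begin{proof}
For a nonzero element $f=\sum c_{ij}(y_n)w_n^iw_{n+1}^j$ of $A_n$, put
\[
d_n(f)=\min\{Ni+j\mid c_{ij}\ne0\}.
\]
We show, by induction on $d=d_n(f)$ and for all $n$ at once, that $f$ is a unit of $O$ times a monomial in the $w_i$. If $d=0$, then $\rho(f)=c_{00}(\phi_n)\neq0$, so $f$ is a unit.

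Suppose $d>0$. By \eqref{eq:rec}, $f=w_{n+1}^dg$ with $g\in A_{n+1}$. Setting $w_{n+1}=0$ in $g$ gives
\[
g_0=\sum_{Ni+j=d}c_{ij}(y_n)\,y_{n+1}^i\ \in\ k(x)[y_{n+1},w_{n+2}]=k(x)[y_n,y_{n+1}].
\]
As a polynomial in $y_n$ and $y_{n+1}$, this is nonzero and has degree at most $d/N$ in $y_{n+1}$, while $w_{n+2}$ has degree $p$ in $y_{n+1}$. If $w_{n+2}^e$ is the highest power of $w_{n+2}$ dividing $g_0$, we obtain
\[
d_{n+1}(g)\le e\le d/(Np)<d.
\]
The induction hypothesis applies to $g$.

Each $y_{n+1}$ is a unit of $O$, so $w_n$ is a unit times $w_{n+1}^N$. Hence every element of $K^*$ is a unit of $O$ times an integral power of a single $w_n$. Since the $w_n$ lie in $m_O$, the lemma follows.
\end{proof}

The map $\rho$ embeds $k_O$ in $k((x))$. Let $\nu$ be the composition of $v$ with the $x$-adic valuation of $k_O$. It has rank two and residue field $k$, and it is centered at $R$. Moreover $\Delta_1=\Z\nu(x)$ and $\Gamma/\Delta_1=\Z[1/N]$.

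Suppose that $\nu$ has an extension $\hat\nu$ centered at some $\widehat R/P$, with value group $\Gamma$. Reducing values modulo $\Delta_1$ gives an extension $\hat v$ of $v$ with values in $\Z[1/N]$. In the fraction field of $\widehat R/P$, put $t_n=y_n-\phi_n$. By \eqref{eq:large}, $\hat\nu(t_0)$ exceeds every element of $\Delta_1$, so
\[
\hat v(t_0)>0.
\]
On the other hand, subtracting $\phi_n=\phi_{n+1}^p+a_n$ from the second equation of \eqref{eq:rec} gives
\begin{equation}\label{eq:tn}
t_n=t_{n+1}^p+w_{n+2}.
\end{equation}
The value $N^{-n-2}$ of $w_{n+2}$ is not divisible by $p$ in $\Z[1/N]$. The two terms on the right therefore have different values, and
\[
\hat v(t_n)=\min\{p\,\hat v(t_{n+1}),\,N^{-n-2}\}.
\]
It follows that $\hat v(t_0)\le p^n\,\hat v(t_n)\le p^nN^{-n-2}$ for every $n$. As $N>p$, this contradicts $\hat v(t_0)>0$.\qed

\subsection{Proof of Theorem \ref{thm:false}(ii)}

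Let $\phi\in xk[[x]]$ be transcendental over $k(x)$, and embed $K=k(x,y,s,u)$ in $k((x))((s))((u))$ by $y\mapsto\phi$. This defines a valuation $\nu$ with value group $\Z^3$, ordered lexicographically, such that
\[
\nu(u)=(1,0,0),\qquad\nu(s)=(0,1,0),\qquad\nu(x)=(0,0,1).
\]
Let $R$, $R'$ and $R''$ be the localizations at the center of $\nu$ of
\[
k[x,u,uy,us],\qquad R[y,s^2],\qquad R[y+s,s^2].
\]
Then $R$ is the local ring of $\mathbf A^4_k$ at the origin, and $R',R''\in\T$. Setting $u=0$, we find
\[
\kappa(P'_1)=k(x,y,s^2),\qquad\kappa(P''_1)=k(x,y+s,s^2).
\]
Every nonzero element of either field has even order in $s$. So the values of these elements lie in $\Lambda=0\times2\Z\times\Z$.

Suppose that $\hat\nu_-$ is scalewise-birational at $R'$ and at $R''$. By the case $\ell=1$ of Definition \ref{def:sb}, if an element of $\widehat{R'}$ or $\widehat{R''}$ has value in $\widehat\Delta_1$, then that value is in $\Lambda$.

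Apply this to $t=y-\phi\in\widehat{R'}$. If $\hat\nu_-(t)\in\widehat\Delta_1$, its second coordinate is even, and it is positive by \eqref{eq:large}. Otherwise $\hat\nu_-(t)$ exceeds all of $\widehat\Delta_1$. In both cases $\hat\nu_-(t)>\nu(s)$. Hence the element $t+s=(y+s)-\phi$ of $\widehat{R''}$ has value $(0,1,0)$. This value lies in $\widehat\Delta_1$ but not in $\Lambda$, a contradiction.\qed

\section{A proof of the corrected theorem}\label{sec:proof}

The value group will be controlled by the following lemma.

\begin{lemma}\label{lem:key}
Let $O$ be a valuation ring of rank at most one dominating a noetherian local subring $S$, with $k_O$ separable algebraic over $k_S$. Let $C$ be a local $S$-algebra with $m_C=m_SC$. Let $D$ be a local ring which is a localization of a quotient of $C\otimes_SO$, with $m_OD\subset m_D$. Then there is $\pi\in m_O$ such that every element of $D$ outside $\bigcap_n\pi^nD$ has the form $au$, with $a\in O$ and $u$ a unit of $D$.
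\end{lemma}

\begin{proof}
The ideal $m_SO$ is finitely generated, hence principal. Choose $\pi\in m_O$ with $m_S\subset\pi O$, and with $\pi\ne0$ unless $O$ is a field. Then $\bar O=O/\pi O$ is a local $k_S$-algebra whose maximal ideal consists of nilpotent elements. By Hensel's lemma, $k_O$ lifts to a subfield $F\subset\bar O$ containing $k_S$.

The ring $D/\pi D$ is a localization of a quotient of
\[
k_C\otimes_{k_S}\bar O=(k_C\otimes_{k_S}F)\otimes_F\bar O.
\]
As $F/k_S$ is separable algebraic, $k_C\otimes_{k_S}F$ is reduced of dimension zero. Its localization $M$ at the contraction of the maximal ideal of $D/\pi D$ is therefore a field, and $D/\pi D$ is a localization of a quotient of $M\otimes_F\bar O$.

Write a nonzero element of $M\otimes_F\bar O$ as $\sum e_i\otimes a_i$, with the $e_i$ linearly independent over $F$. Since $O$ is a valuation ring, we may assume that $a_i=a_1b_i$ with $b_1=1$. Then $\sum e_i\otimes b_i$ has nonzero image in $M\otimes_Fk_O=M$. The kernel of $M\otimes_F\bar O\to M$ is a nil ideal, so $\sum e_i\otimes b_i$ is a unit. Consequently every $z\in D$ can be written
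\[
z=au+\pi z_1,\qquad a\in O,\quad u\in D^*,\quad z_1\in D.
\]
If $a\notin\pi O$, then $\pi=ac$ with $c\in m_O$, and $z=a(u+cz_1)$ has the required form. If $a\in\pi O$, then $z\in\pi D$. Thus an element not of the required form is $\pi$ times another such element, and it lies in $\bigcap_n\pi^nD$.
\end{proof}

Condition (Z) implies (S). Indeed, by (C) it suffices to adjoin to $R$ finitely many elements of $R_\nu$ lifting transcendence bases of the extensions $K_\ell/\kappa(P_\ell)$, and to localize. From now on we assume (S), and we fix $R_0\in\T$ for which it holds. It then holds for every $R'\supset R_0$.

For a subfield $E\subset K_{\ell-1}$, let $\bar E\subset K_\ell$ be the residue field of $\nu_\ell|_E$. If (Z) holds, put
\[
\E_0=\{K\},\qquad\E_\ell=\{\kappa(P_\ell)\}\cup\{\bar E\mid E\in\E_{\ell-1}\}\quad(0<\ell<r).
\]
By induction, $\E_\ell$ is a finite chain of subfields of $K_\ell$ with smallest member $\kappa(P_\ell)$. If (Z) fails, let all the $\E_\ell$ be empty. These chains serve only to obtain the assertion at $R$ itself.

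Suppose given a valued field $L_\ell\supset K_\ell$ with valuation ring $W_\ell$, and a local homomorphism of $R_\nu$-algebras $f_\ell:\bR\to W_\ell$. For $R'\in\T$ and a field $E$ with $\kappa(P'_\ell)\subset E\subset K_\ell$, let $E\langle R'\rangle$ be the subfield of $L_\ell$ generated by $E$ and $f_\ell(\widehat{R'})$. Call the pair $(R',E)$ \emph{good} if $E\langle R'\rangle/E$ is immediate.

\begin{proposition}\label{prop:main}
For $0\le\ell<r$ there exist $L_\ell$ and $f_\ell$ as above such that:
\begin{enumerate}
\item[(a)] $L_\ell$ is the fraction field of $f_\ell(\bR)$;
\item[(b)] if $R'$ is sufficiently large, all the pairs $(R',E)$ are good;
\item[(c)] the pairs $(R,E)$ with $E\in\E_\ell$ are good;
\item[(d)] for $\ell>0$, $f_\ell$ is the composition of $f_{\ell-1}$ with a surjection $W_{\ell-1}\to W_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use descending induction on $\ell$. The valuation of $K_{r-1}$ has rank one and $m_{R'}$ is finitely generated. So the map $R'\to K_{r-1}$ is continuous for the $m_{R'}$-adic topology, and it extends uniquely to a continuous map from $\widehat{R'}$ to the completion of $K_{r-1}$. These maps are compatible and define $f_{r-1}$; we define $L_{r-1}$ by (a). Every pair $(R',E)$ is good, because $E\langle R'\rangle$ lies in the completion of $E$.

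Now let $0<\ell<r$ and suppose $f_\ell$ constructed. Let $O\subset K_{\ell-1}$ be the valuation ring of $\nu_\ell$. It is the union of the local rings $S'=(R'/P'_{\ell-1})_{P'_\ell}$, which it dominates.

\medskip
\emph{Step 1. Formal fibres.} A \emph{stage} is a pair $\sigma=(R',S)$, where $R'\in\T$ and $S$ is a local ring with $S'\subset S\subset O$, essentially of finite type over $S'$ and dominated by $O$. The map $f_\ell$ and the residue map of $O$ define a homomorphism $\widehat{R'}\otimes_{R'}S\to L_\ell$. Let $B_\sigma$ be the localization of $\widehat{R'}\otimes_{R'}S$ at its kernel.

This is a noetherian local ring, flat over $S$, with residue field $k_S\langle R'\rangle$. Its closed fibre $\bar B_\sigma=B_\sigma/m_SB_\sigma$ is a localization of $\widehat{R'}\otimes_{R'}k_S$, and so is regular by (A). For the stage $(R',S')$ we write $B'$ and $\bar B'$. Since $\bar B'$ is a localization of a quotient of $\widehat{R'}$, (C) gives
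\begin{equation}\label{eq:bound}
\dim\bar B'\le\dim R.
\end{equation}

Let $\sigma=(R',S)$ and $\tau=(R'',T)$ be stages with $R'\subset R''$ and $S\subset T$. There is a natural local map $B_\sigma\to B_\tau$, and we claim:
\begin{equation}\label{eq:claim}
\parbox{0.82\textwidth}{if $k_T/k_S$ is separable, every regular system of parameters of $\bar B_\sigma$ is part of a regular system of parameters of $\bar B_\tau$.}
\end{equation}
By (B), it suffices to show that $\bar B_\sigma\to\bar B_\tau$ is regular. This map is a localization of the composition
\[
\widehat{R'}\otimes_{R'}k_S\longrightarrow\widehat{R'}\otimes_{R'}k_T\longrightarrow\widehat{R''}\otimes_{R''}k_T.
\]
The first arrow is a base change of a finitely generated separable field extension, so it is regular. The second is a base change of $Q\to\widehat{R''}$, where $Q=\widehat{R'}\otimes_{R'}R''$. The ring $Q$ is excellent, and $Q/m_{R''}^nQ=R''/m_{R''}^n$ for all $n$. Hence $\widehat{R''}$ is the completion of $Q$ at a maximal ideal, and the second arrow is regular by (A). This proves \eqref{eq:claim}.

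\medskip
\emph{Step 2. The choice of parameters.} Write $\E_{\ell-1}=\{E_1\subset\dots\subset E_n\}$, with $n=0$ if (Z) fails. Choose stages $\sigma_i=(R,S_i)$ such that
\[
S_1\subset\dots\subset S_n,\qquad S_i\subset E_i,\qquad\bar E_i/k_{S_i}\text{ is algebraic}.
\]
To do so, start with $(R/P_{\ell-1})_{P_\ell}$. For each $i$ in turn, adjoin elements of $O\cap E_i$ lifting a transcendence basis of $\bar E_i/\kappa(P_\ell)$, which is finite by (C), and localize.

Consider the rings $R'\supset R_0$ such that $S'$ contains all the $S_i$ and (b) holds for $f_\ell$ at $R'$ and at every larger ring. By \eqref{eq:bound}, one of them, say $R^*$, maximizes $\dim\bar B'$. Let $\sigma_{n+1}=(R^*,S^*)$ be the corresponding stage.

The residue extensions along $\sigma_1,\dots,\sigma_{n+1}$ are separable, because $K_\ell$ has characteristic zero when $n>0$. Applying \eqref{eq:claim} repeatedly, we find lists $\mathbf t_i$ of elements of $B_{\sigma_i}$ such that $\mathbf t_i$ lifts a regular system of parameters of $\bar B_{\sigma_i}$ and $\mathbf t_{i+1}$ contains the image of $\mathbf t_i$. Put $\mathbf t=\mathbf t_{n+1}$.

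For $R'\supset R^*$ the extension $k_{S'}/k_{S^*}$ is separable, by (S). So $\mathbf t$ lifts part of a regular system of parameters of $\bar B'$. By the maximality of the dimension, it lifts a whole one. By (B), the ring
\[
C'=B'/(\mathbf t)
\]
is flat over $S'$, with maximal ideal $m_{S'}C'$. Likewise $B_{\sigma_i}/(\mathbf t_i)$ has maximal ideal generated by $m_{S_i}$.

\medskip
\emph{Step 3. The valuation ring.} Let $\bC=\varinjlim C'$, the limit being over $R'\supset R^*$. This local ring is a localization of a quotient of $\bR$, and its residue field is $L_\ell$ by (a). The local map $O=\varinjlim S'\to\bC$ is a direct limit of flat maps, hence faithfully flat. Therefore the ideal
\[
J=\bigcap_{0\ne a\in O}a\bC
\]
satisfies $J\cap O=\bigcap_{a\neq0}aO=(0)$. Since $O$ has rank one, $\bigcap_j\pi^j\bC\subset J$ for every $\pi\in m_O$.

Consider a stage $(R',S)$, a ring $C$ and a field $E$ of one of the following two kinds:
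\begin{enumerate}
\item[(I)] $R'\supset R^*$, $S=S'$, $C=C'$, and $\kappa(P'_{\ell-1})\subset E\subset K_{\ell-1}$;
\item[(II)] $R'=R$, $S=S_i$, $C=B_{\sigma_i}/(\mathbf t_i)$, and $E=E_i$, where $1\le i\le n$.
\end{enumerate}
In both cases $C$ maps to $\bC$. Moreover $O\cap E$ dominates $S$, and its residue field $\bar E$ is separable algebraic over $k_S$. Let $D\subset\bC$ be the image of $C\otimes_S(O\cap E)$, localized at the contraction of $m_{\bC}$. Its residue field is $\bar E\langle R'\rangle$. Lemma \ref{lem:key}, applied to the valuation ring $O\cap E$, gives:
\begin{equation}\label{eq:form}
\text{every element of }D\setminus J\text{ is }au,\text{ with }0\ne a\in O\cap E\text{ and }u\in D^*.
\end{equation}

Take $E=K_{\ell-1}$ in (I) and let $R'$ vary. Then \eqref{eq:form} shows that every nonzero element of $\widetilde O=\bC/J$ is a nonzero element of $O$ times a unit. Since $O$ injects into $\widetilde O$, the ring $\widetilde O$ is a domain. It is then a valuation ring, dominating $O$ and with residue field $L_\ell$.

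Let $L_{\ell-1}$ be the fraction field of $\widetilde O$, and let $W_{\ell-1}\subset\widetilde O$ be the preimage of $W_\ell$. This is a valuation ring, and it meets $K_{\ell-1}$ in $R_\nu/\mm_{\ell-1}$. The natural map $\bR\to\widetilde O$ lifts $f_\ell$. It is therefore a local homomorphism $f_{\ell-1}:\bR\to W_{\ell-1}$, and (a) and (d) hold.

\medskip
\emph{Step 4. Good pairs.} It remains to show that $(R',E)$ is good in cases (I) and (II). Let $0\ne z\in E\langle R'\rangle$. Then $z$ is a quotient of two elements of the image of $D$ in $\widetilde O$. By \eqref{eq:form}, $z=au$, where $a\in E^*$ and $u$ is a unit of $\widetilde O$ whose residue $\bar u$ lies in $\bar E\langle R'\rangle$.

The pair $(R',\bar E)$ is good for $f_\ell$. In case (I) this follows from the choice of $R^*$, and in case (II) from $\bar E\in\E_\ell$. By \eqref{eq:imm} there is a unit $b$ of $O\cap E$ with $\bar u/\bar b\in1+m_{W_\ell}$. Then $z/(ab)\in1+m_{W_{\ell-1}}$. By \eqref{eq:imm} again, $(R',E)$ is good.
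\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:true}]
Let $\hat\nu_-$ be the valuation of $L_0$, and let $\tilde H'_0$ be the kernel of $f_0$ on $\widehat{R'}$. These data form an extension along $\T$. By (a) and (b), $L_0=\bigcup K\langle R'\rangle$ is immediate over $K$. So the value group and the residue field do not change.

Let $R'$ be large enough for (b) to hold for all $\ell$; under (Z) we also allow $R'=R$. In either case the pair $(R',\kappa(P'_\ell))$ is good for $0\le\ell<r$. The algebras $G$ and $\widehat G$ both have degree zero part $k_{R'}$.

Let $\xi\in\widehat{R'}$ have value in $\Delta_\ell$. The kernel $\mathfrak M$ of $W_0\to W_\ell$ is a prime lying over $\mm_\ell$. It thus consists of the elements whose value is not in $\Delta_\ell$, and $f_\ell(\xi)\neq0$. By \eqref{eq:imm}, there are $a,b\in R'\setminus P'_\ell$ with
\[
f_\ell(\xi b-a)\in a\,m_{W_\ell}.
\]
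Since $a\notin\mathfrak M$, we have $\mathfrak M\subset a\,m_{W_0}$. Hence $f_0(\xi b-a)\in a\,m_{W_0}$. In terms of initial forms, this says that
\[
\ini(\xi)\,\ini(b)=\ini(a)\in G,
\]
where $\ini(b)\in G$ has degree $\nu(b)\in\Delta_\ell$. Thus $\hat\nu_-$ is scalewise-birational at $R'$.
\end{proof}

\begin{remark}
The example of Theorem \ref{thm:false}(i) shows how the proof breaks down without (S). There $K_1=k(x,\phi_0,\phi_1,\dots)$ is an infinite purely inseparable extension of $k(x,\phi_0)$. By \eqref{eq:tn}, the element $t_n$ becomes a $p$-th power in the formal fibre of a later stage, so the conclusion of \eqref{eq:claim} fails.
\end{remark}

\end{document}
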